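\documentclass[10pt]{article}

\usepackage{amsmath,amsfonts,amssymb}
\usepackage{theorem}

\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{Definition}{Definition}

{ \theorembodyfont{\rmfamily}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]
}

\newenvironment{proof}
  {\begin{trivlist}
  \item[\textit{\quad\quad\textsc{ Proof.}}]}
  {$\square$\end{trivlist}}

\newcommand{\pf}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spin}{\mathrm{Spin}}

\title{Superposition of Quaternion Algebras and a Non-Rational
Homogeneous Space with Connected Isotropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
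We give a negative answer to the rationality problem for homogeneous
spaces with connected isotropy. Over any algebraically closed field of
characteristic different from two, we find a connected semisimple subgroup
$H$ of $G=\Sp_8\times\Spin_9^{\,6}$ such that $G/H$ is not stably rational,
nor even retract rational. The two groups are extracted from a superposition
law for eleven quaternion algebras. The obstruction is a joint invariant of
this law, a non-zero unramified cohomology class of degree three. Over the
complex numbers, the integral Hodge conjecture fails on every smooth
compactification of $G/H$.
\end{abstract}


\section{Introduction and Main Results}

A connected linear algebraic group $G$ over an algebraically closed field is
a rational variety, so each of its homogeneous spaces $G/H$ is unirational.
The \emph{rationality problem} asks whether $G/H$ is rational. For finite $H$
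the answer is negative, by Saltman's solution of Noether's problem
\cite{Saltman}. For \emph{connected} $H$ the question has remained open, even
over $\mathbb C$. Chin and Zhang \cite[Problem 1.1]{CZ} trace it back to
Haboush \cite{Haboush}, who suggested a negative answer. The survey
\cite{CTS} describes the surrounding theory.

The results known to us all go in the positive direction. Spherical
homogeneous spaces are rational. For connected $H$, Chin and Zhang \cite{CZ}
prove rationality when $H$ is solvable, and in characteristic zero when
$\dim G/H\leq 10$, or when $H$ has maximal rank and the simple factors of $G$
have type $A$, $C$, $B_3$ or $G_2$. Saltman's obstruction, the unramified
Brauer group, vanishes for connected $H$ in characteristic zero. This is due
to Bogomolov \cite{Bogomolov} for $G=\GL_N$ and to Borovoi, Demarche and
Harari \cite{BDH} in general. The next obstruction is unramified cohomology
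of degree three. For $G=\GL_N$ it has been shown to vanish for large classes
of reductive groups $H$, by Merkurjev \cite{Merkurjev16} and Baek
\cite{Baek}. Here we show that it need not vanish for other groups $G$.

Our method resembles the treatment of Lie's superposition theorem by
Bl\'azquez-Sanz and Morales-Ruiz \cite{BM}. Following Vessiot, they take as
the primary object a law that binds several solutions together. They recover
the group from the law, and control it through its principal orbits in a
cartesian power. We work with quaternion algebras in place of solutions
of a differential equation. We first write down a law relating several
algebras, chosen so that one of its joint invariants can never ramify. We then
read off the groups $G$ and $H$ from the law. Finally, principal orbits in a
cartesian power give a generic family, from which we show that the invariant
is not zero.

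Two ingredients are classical. The joint invariant is the Pfister form
attached to two linked quaternion algebras, which goes back to Elman and Lam
\cite{EL}. Related invariants of families of algebras are studied in
\cite{Peyre95,CGV}. The device of killing some symbols by function fields of
Pfister quadrics, so that a surviving symbol becomes unramified, is due to
Colliot-Th\'el\`ene and Ojanguren \cite{CTO}, and was developed by Peyre
\cite{Peyre93}. What we add is a configuration in which this happens for
torsors under a connected group, and its realization as a homogeneous space.

The example is determined by seven triples of indices:
\begin{equation}\label{triples}
\begin{array}{llll}
\ell_0=\{1,2,3\}, & \ell_1=\{2,4,5\}, & \ell_2=\{3,4,6\}, & \ell_3=\{3,5,7\},\\
                  & \ell_4=\{1,8,9\}, & \ell_5=\{3,8,10\}, & \ell_6=\{3,9,11\}.
\end{array}
\end{equation}
Let $\rho_0\colon\SL_2^{11}\to\Sp_8$ be the tensor product of the standard
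representations of the three factors indexed by $\ell_0$. For $j=1,\ldots,6$,
the orthogonal sum of the adjoint representations of the three factors indexed
by $\ell_j$ is a morphism $\SL_2^{11}\to\SO_9$. Let
$\rho_j\colon\SL_2^{11}\to\Spin_9$ be its lift. We put
\begin{equation}\label{groups}
G=\Sp_8\times\Spin_9^{\,6},\qquad
H=(\rho_0,\ldots,\rho_6)(\SL_2^{11}),\qquad M=G/H.
\end{equation}
Both groups are connected and semisimple, $G$ is simply connected, and $M$ is
an affine variety of dimension $7\cdot36-33=219$.

\medskip

{\bf Theorem \ref{Tmain}.}
\emph{Over any algebraically closed field $k$ of characteristic different from
$2$, we have $H^3_{\rm nr}(k(M)/k,\mathbb Z/2)\neq0$. The homogeneous space $M$
is not retract rational. In particular it is neither rational nor stably
rational.}

\medskip

By the result of \cite{BDH} quoted above, in characteristic zero the
obstruction cannot be lowered to degree two. In the language of \cite{BM}, the
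phase space of a transitive algebraic Lie-Vessiot system may have no rational
system of coordinates, even when the isotropy is connected. The same class
also obstructs the algebraicity of Hodge classes.

\medskip

{\bf Theorem \ref{THodge}.}
\emph{Let $k=\mathbb C$, and let $X$ be a smooth projective variety birational
to $M$. There is an integral Hodge class of degree four on $X$ which is not
algebraic, although twice this class is algebraic.}


\section{Quadratic Forms and Residues}

{\bf Notation.} We fix an algebraically closed field $k$ of characteristic
different from $2$. All other fields are extensions of $k$. We write $H^n(F)$
for the Galois cohomology group $H^n(F,\mathbb Z/2)$, and $(a)\in H^1(F)$ for
the class of $a\in F^*$. The Witt ring of $F$ is $W(F)$, and $I^nF$ is the
$n$-th power of its fundamental ideal. Since $-1$ is a square, we have $2=0$ in
$W(F)$ and $(a)(a)=0$ in $H^2(F)$. Pfister forms are written
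$$\pf{a_1,\ldots,a_n}=\langle1,a_1\rangle\otimes\cdots\otimes\langle1,a_n\rangle.$$
Quaternion algebras are allowed to be split. The algebra $Q=(a,b)$ has class
$[Q]=(a)(b)\in H^2(F)$ and norm form $\pf{a,b}$.

\medskip

We use the following published results.

\begin{itemize}
\item[(F1)] For $n=2,3$ there are homomorphisms $e_n\colon I^nF\to H^n(F)$,
compatible with field extensions and vanishing on $I^{n+1}F$, such that
$e_n\pf{a_1,\ldots,a_n}=(a_1)\cdots(a_n)$. They are the Clifford invariant and
the Arason invariant \cite{Arason}.

\item[(F2)] (Albert \cite[Chapter III, \S4]{Lam}.) If the tensor product of two
quaternion algebras is not a division algebra, then they can be written as
$(x,y)$ and $(x,z)$.

\item[(F3)] (Arason \cite[Satz 5.6]{Arason}.) Let $\pi$ be an anisotropic
$3$-fold Pfister form over $F$, and $F(\pi)$ the function field of its quadric.
Then $\pi$ is hyperbolic over $F(\pi)$, and the kernel of
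$H^3(F)\to H^3(F(\pi))$ is $\{0,e_3(\pi)\}$.

\item[(F4)] (\cite[Chapter VI, \S1]{Lam}, \cite{Arason}.) For $F=\kappa((t))$
there are decompositions
$$W(F)=W(\kappa)\oplus\langle t\rangle W(\kappa),\qquad
H^n(F)=H^n(\kappa)\oplus(t)\,H^{n-1}(\kappa).$$
In both cases the \emph{residue} $\partial$ is the projection that takes the
coefficient in the second summand. We have $\partial(I^3F)\subset I^2\kappa$
and $\partial\circ e_3=e_2\circ\partial$.
\end{itemize}

The completion of a discrete valuation ring containing $k$ is isomorphic, as a
$k$-algebra, to $\kappa[[t]]$, where $\kappa$ is the residue field. Thus each
discrete valuation of a field $K$ which is trivial on $k$ has a residue map
$H^3(K)\to H^2(\kappa)$.

\begin{Definition}
A class in $H^3(K)$ is unramified if its residue vanishes at every discrete
valuation of rank one of $K$ which is trivial on $k$. These classes form the
group $H^3_{\rm nr}(K/k,\mathbb Z/2)$.
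\end{Definition}

A variety is \emph{retract rational} if the identity of some dense open subset
factors through an open subset of an affine space. Stably rational varieties
are retract rational.

\begin{itemize}
\item[(F5)] If $Y$ is a retract rational variety over $k$, then
$H^3_{\rm nr}(k(Y)/k,\mathbb Z/2)=0$. See \cite{CTO} for the stably rational
case and \cite[\S2]{Merkurjev08} in general.
\end{itemize}


\section{A Superposition Law for Quaternion Algebras}

We consider eleven vectors of $V=\mathbb F_2^4$:
$$\begin{array}{llll}
v_1=1000, & v_2=0100, & v_3=1100, & \\
v_4=0010, & v_5=0110, & v_6=1110, & v_7=1010,\\
v_8=0001, & v_9=1001, & v_{10}=1101, & v_{11}=0101.
\end{array}$$
The sets of indices
$$\Pi_1=\{1,2,3,4,5,6,7\},\qquad \Pi_2=\{1,2,3,8,9,10,11\}$$
list the non-zero vectors of two subspaces $V_1$, $V_2$ of dimension three.
Geometrically they are two Fano planes, which meet along the line $\ell_0$.

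We add subsets of $\{1,\ldots,11\}$ by symmetric difference. Let $C$ be the
vector space of the subsets $S$ with $\sum_{i\in S}v_i=0$. Its dimension is
$11-4=7$. The triples \eqref{triples} belong to $C$, and their largest elements
are distinct. Hence they form a basis of $C$. We call \emph{line} any element
of $C$ with three members.

\begin{Definition}
A linear family over $F$ is a family $Q_1,\ldots,Q_{11}$ of quaternion algebras
over $F$ such that
$$\sum_{i\in\ell_j}[Q_i]=0,\qquad j=0,\ldots,6.$$
Equivalently, there is a linear map $V\to H^2(F)$ sending each $v_i$ to $[Q_i]$.
\end{Definition}

In a linear family, $Q_1,Q_2,Q_4,Q_8$ play the role of a fundamental system of
solutions, and the other algebras are obtained from them by superposition. We
write $n_i\in W(F)$ for the norm form of $Q_i$, and we put
$$n(S)=\sum_{i\in S}n_i,\qquad S\in C.$$
The map $S\mapsto n(S)$ is additive, because $2=0$ in $W(F)$.

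\begin{proposition}\label{Ppfister}
In a linear family, $n(\ell)$ is the class of a $3$-fold Pfister form for each
line $\ell$. Therefore $n(S)\in I^3F$ for all $S\in C$.
\end{proposition}

\begin{proof}
The tensor product of two of the algebras indexed by $\ell$ is Brauer
equivalent to the third one, so it is not a division algebra. By (F2) the three
algebras are $(x,y)$, $(x,z)$ and $(x,yz)$. Then
\begin{equation}\label{linked}
n(\ell)=\pf{x}\bigl(\langle1,y\rangle+\langle1,z\rangle+\langle1,yz\rangle\bigr)
=\pf{x}\langle1,y,z,yz\rangle=\pf{x,y,z}.
\end{equation}
The second assertion holds because $C$ is spanned by lines.
\end{proof}

\begin{Definition}
The joint invariants of a linear family are the classes
$$s(S)=e_3(n(S))\in H^3(F),\qquad S\in C.$$
\end{Definition}

\begin{example}[Triangular families]\label{Etriangular}
Let $F=k(a,b,c)$, and let $A\subset F^*/F^{*2}$ be the subgroup generated by the
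three variables. The class $\omega=(a)(b)(c)$ is not zero, as one sees by taking
three successive residues. Any basis $x,y,z$ of $A$ satisfies
$(x)(y)(z)=\omega$.

Given a non-zero vector $w\in V$, choose a linear surjection
$f\colon V\to\Lambda^2A$ with kernel $\{0,w\}$. Since $\dim A=3$, each $f(v_i)$
can be written as $x_i\wedge y_i$. The algebras $Q_i=(x_i,y_i)$ form a linear
family.

Let $\ell$ be a line. If $w$ is one of its three vectors, then one of its
algebras is split and the other two are isomorphic, so $s(\ell)=0$. Otherwise
the images of the three vectors are $x\wedge y$, $x\wedge z$ and $x\wedge yz$
for some basis $x,y,z$ of $A$, and \eqref{linked} gives $s(\ell)=\omega$.

For $S\in C$, put $\varepsilon_w(S)=1$ if $w=v_i$ for some $i\in S$, and
$\varepsilon_w(S)=0$ otherwise. We obtain
\begin{equation}\label{triangular}
s(S)=\bigl(|S|+\varepsilon_w(S)\bigr)\,\omega,
\end{equation}
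since both sides are additive in $S$ and they agree on lines.
\end{example}

The complete law asks that six of the seven basic relations hold for the norm
forms themselves.

\begin{Definition}
A linear family satisfies the superposition law if
\begin{equation}\label{law}
n(\ell_1)=n(\ell_2)=\cdots=n(\ell_6)=0\quad\mbox{in } W(F).
\end{equation}
\end{Definition}

\begin{lemma}\label{Lnull}
Consider a linear family that satisfies the superposition law, and let
$m\in\{1,2\}$. Then:
\begin{itemize}
\item[(i)] $s(\Pi_m)=s(\ell_0)$.
\item[(ii)] Each $i\in\Pi_m$ with $i\neq m$ lies on a line $\ell\subset\Pi_m$
such that $n(\ell)=0$.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ We have $\Pi_1=\ell_0+\ell_2+\ell_3$ and $\Pi_2=\ell_0+\ell_5+\ell_6$.

\noindent
$(ii)$ The union of $\ell_1,\ell_2,\ell_3$ is $\Pi_1\setminus\{1\}$, and the
union of $\ell_4,\ell_5,\ell_6$ is $\Pi_2\setminus\{2\}$.
\end{proof}


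\section{The Groups of the Superposition Law}

We now show that the groups \eqref{groups} encode the two levels of the law. The
group $H$ corresponds to linear families, and the group $G$ imposes
\eqref{law}. We use the standard dictionary between torsors and Galois
cohomology \cite{Serre}.

\subsection{Torsors and Linear Families}

The kernel $Z$ of $(\rho_0,\ldots,\rho_6)$ lies in the center $\mu_2^{11}$ of
$\SL_2^{11}$, since each index occurs in some triple. The morphism $\rho_j$ sends
a central element $(\epsilon_1,\ldots,\epsilon_{11})$ to
$\prod_{i\in\ell_j}\epsilon_i\in\mu_2$. For $j=0$ this is clear. For $j\geq1$ it
holds because the inclusion $\Spin_3\subset\Spin_9$ sends $-1$ to $-1$. As the
triples are independent, these seven characters identify $\mu_2^{11}/Z$ with
$\mu_2^7$. Hence $H=\SL_2^{11}/Z$ is a central extension
\begin{equation}\label{extension}
1\to\mu_2^7\to H\to\PGL_2^{11}\to1.
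\end{equation}
Torsors under $\PGL_2$ correspond to quaternion algebras. So an $H$-torsor over
$F$ has an associated family $Q_1,\ldots,Q_{11}$.

\begin{proposition}\label{Plinear}
The families associated to $H$-torsors over $F$ are exactly the linear families
over $F$.
\end{proposition}

\begin{proof}
A family comes from $H^1(F,H)$ if and only if it is killed by the connecting map
$H^1(F,\PGL_2^{11})\to H^2(F)^7$ of \eqref{extension}. For the extension
$\SL_2\to\PGL_2$ the connecting map is $Q\mapsto[Q]$. By functoriality, the
$j$-th component of the connecting map of \eqref{extension} is
$\sum_{i\in\ell_j}[Q_i]$.
\end{proof}

The projection $G\to M$ is an $H$-torsor, so its fiber over a point of $M(F)$ is
an $H$-torsor over $F$.

\begin{proposition}\label{Plaw}
An $H$-torsor over $F$ is isomorphic to the fiber of $G\to M$ over a point of
$M(F)$ if and only if its associated family satisfies the superposition law.
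\end{proposition}

\begin{proof}
By \cite[Chapter I, \S5.4]{Serre}, the fibers are exactly the $H$-torsors that
induce the trivial $G$-torsor. We examine each factor of $G$.

Every torsor under $\Sp_8$ is trivial. A torsor under $\Spin_9$ is trivial if and
only if the induced $\SO_9$-torsor is trivial. This follows from the exact
sequence
$$\SO_9(F)\to F^*/F^{*2}\to H^1(F,\Spin_9)\to H^1(F,\SO_9),$$
whose first map, the spinor norm of an isotropic form, is surjective.

The set $H^1(F,\SO_9)$ classifies quadratic forms of dimension $9$ and trivial
discriminant. Its base point has Witt class $\langle1\rangle$. Under the adjoint
representation $\PGL_2\simeq\SO_3$, the algebra $(a,b)$ corresponds to the form
$\langle a,b,ab\rangle$, whose Witt class is $\pf{a,b}+\langle1\rangle$. Hence the
$\SO_9$-torsor induced by $\rho_j$ has Witt class
$$\sum_{i\in\ell_j}\bigl(n_i+\langle1\rangle\bigr)=n(\ell_j)+\langle1\rangle.$$
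It is trivial if and only if $n(\ell_j)=0$.
\end{proof}

\subsection{Principal Orbits and Generic Families}

Let $E$ be a faithful representation of $H$, of dimension $r$. The bases of $E$
form an open subset $U\simeq\GL_r$ of the cartesian power $E^r$, and $U$ is a
union of principal orbits of $H$. The quotient $B=U/H$ is a smooth irreducible
variety, and $U\to B$ is an $H$-torsor. Since $H^1(F,\GL_r)$ is trivial, every
$H$-torsor over any field $F$ is the fiber of $U\to B$ over a point of $B(F)$,
again by \cite[Chapter I, \S5.4]{Serre}.

\begin{Definition}
The generic linear family is the family over $k(B)$ associated to the generic
fiber of $U\to B$.
\end{Definition}

The next lemma is a case of the specialization theorem for cohomological
invariants \cite[Part I, \S12]{GMS}. We recall its proof.

\begin{lemma}[(Specialization Lemma)]\label{Lspecial}
Let $T\to Y$ be an $H$-torsor over a smooth irreducible $k$-variety, and let
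$S\in C$. If $s(S)$ vanishes for the generic fiber, then it vanishes for the
fiber over any point of $Y(F)$, for any field $F$.
\end{lemma}

\begin{proof}
The invariant $s(S)$ commutes with field extensions. So it is enough to treat
the fiber over a scheme point $y\in Y$. Let $t_1,\ldots,t_d$ be a regular system
of parameters at $y$. The prime ideals $(t_1,\ldots,t_j)$ form a chain of
specializations from the generic point to $y$, and each step is given by a
discrete valuation ring containing $k$.

It is therefore enough to consider a torsor over such a ring, and we may replace
the ring by its completion $\kappa[[t]]$. Since $H$ is smooth, Hensel's lemma shows
that the torsor is obtained from its special fiber by extension of scalars.
Hence the invariant of the generic fiber is the image of the invariant of the
special fiber under $H^3(\kappa)\to H^3(\kappa((t)))$. This map is injective by
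(F4).
\end{proof}


\section{Local Theorem}

\begin{theorem}\label{Tlocal}
If a linear family over $F=\kappa((t))$ satisfies the superposition law, then
$\partial s(\ell_0)=0$.
\end{theorem}

We first compute residues for an arbitrary linear family over $F$. By (F4) we can
write in a unique way
$$[Q_i]=q_i+(t)(d_i),\qquad q_i\in H^2(\kappa),\quad d_i\in\kappa^*/\kappa^{*2}.$$
Since the family is linear, there are linear maps
$$q\colon V\to H^2(\kappa),\qquad d\colon V\to\kappa^*/\kappa^{*2},$$
with $q(v_i)=q_i$ and $d(v_i)=d_i$. We say that the index $i$ is \emph{ramified}
if $d_i\neq1$.

Each square class of $F$ contains an element $a$ or $ta$ with $a\in\kappa^*$, and
$(ta,tb)\simeq(ab,tb)$. So each quaternion algebra over $F$ has the form $(a,b)$
or $(a,tb)$, with $a,b\in\kappa^*$. In the second case it is split when $a$ is a
square. Therefore:
\begin{itemize}
\item[(a)] If $i$ is not ramified, then $Q_i$ is defined over $\kappa$ and
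$\partial n_i=0$.
\item[(b)] If $i$ is ramified, then $Q_i=(d_i,tu_i)$ for some $u_i\in\kappa^*$. In
this case $q_i=(d_i)(u_i)$ and
$\partial n_i=\langle u_i\rangle\pf{d_i}=\pf{d_i}+\pf{d_i,u_i}$.
\end{itemize}

\begin{lemma}[(Residue Formula)]\label{Lresidue}
For $S\in C$, the form $D(S)=\sum_{i\in S}\pf{d_i}$ belongs to $I^2\kappa$, and
$$\partial s(S)=e_2(D(S))+\sum_{i\in S,\ d_i=1}q_i.$$
\end{lemma}

\begin{proof}
Note that $\pf{d_i}=0$ when $i$ is not ramified. By (a) and (b),
$$\partial n(S)=D(S)+\sum_{i\in S,\ d_i\neq1}\pf{d_i,u_i}.$$
The left side lies in $I^2\kappa$ by Proposition \ref{Ppfister} and (F4), and
hence so does $D(S)$. Applying $e_2$ we get
$$\partial s(S)=e_2(D(S))+\sum_{i\in S,\ d_i\neq1}q_i.$$
Since $\sum_{i\in S}q_i=0$, the sum over the ramified indices equals the sum over
the other indices.
\end{proof}

\begin{lemma}\label{Lline}
If $i$ is the only index of a line $\ell$ that is not ramified, then
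$\partial s(\ell)=q_i$.
\end{lemma}

\begin{proof}
The map $d$ is linear, so it takes the same value at the two other vectors of
$\ell$. Hence $D(\ell)=0$, and we apply Lemma \ref{Lresidue}.
\end{proof}

\begin{lemma}\label{Lplane}
Let $m\in\{1,2\}$. If $\partial s(\Pi_m)\neq0$, then $\Pi_m$ contains exactly one
index $i$ that is not ramified, and $q_i=\partial s(\Pi_m)$.
\end{lemma}

\begin{proof}
Let $x,y,z$ be a basis of $V_m$. Since $\Pi_m$ has seven elements and $2=0$,
$$D(\Pi_m)=\sum_{v\in V_m}\langle d(v)\rangle=\pf{d(x),d(y),d(z)}\in I^3\kappa.$$
Put $N=V_m\cap\ker d$. Lemma \ref{Lresidue} gives
$$\partial s(\Pi_m)=\sum_{v\in N}q(v)=q\Bigl(\sum_{v\in N}v\Bigr).$$
The sum of all vectors of a finite $\mathbb F_2$-vector space is zero, unless the
space has dimension one. So $N=\{0,v_i\}$ for some $i\in\Pi_m$, and the residue
is $q_i$.
\end{proof}

\subsubsection*{The Two Planes Impose Opposite Conditions}

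We now prove Theorem \ref{Tlocal}. Assume that the family satisfies the
superposition law and that $\partial s(\ell_0)\neq0$. Let $m\in\{1,2\}$. By Lemma
\ref{Lnull}(i) and Lemma \ref{Lplane}, there is exactly one index $i\in\Pi_m$ that
is not ramified, and $q_i\neq0$.

Suppose that $i\neq m$. By Lemma \ref{Lnull}(ii), $i$ lies on a line
$\ell\subset\Pi_m$ with $n(\ell)=0$. The two other indices of $\ell$ are ramified.
Then Lemma \ref{Lline} gives $q_i=\partial s(\ell)=0$, which is false. Hence $i=m$.

Taking $m=1$, we find that the index $2\in\Pi_1$ is ramified. Taking $m=2$, we
find that it is not ramified. This contradiction proves Theorem \ref{Tlocal}.


\section{Global Theorem}

\begin{theorem}\label{Tglobal}
There is a field $F$, and a linear family over $F$ that satisfies the
superposition law, such that $s(\ell_0)\neq0$.
\end{theorem}

\subsubsection*{The Generic Joint Invariants are Independent}

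\begin{lemma}\label{Lindependent}
For the generic linear family, the classes $s(\ell_0),\ldots,s(\ell_6)$ are
linearly independent in $H^3(k(B))$.
\end{lemma}

\begin{proof}
The triples are a basis of $C$ and $s$ is additive. So we must show that
$s(S)\neq0$ for each non-empty $S\in C$.

If $|S|$ is even, let $w=v_i$ for some $i\in S$. If $|S|$ is odd, let $w=0011$,
which is none of the vectors $v_i$. In both cases $|S|+\varepsilon_w(S)$ is odd. By
\eqref{triangular}, the triangular family attached to $w$ has $s(S)=\omega\neq0$.

By Proposition \ref{Plinear}, this family is associated to an $H$-torsor, and
that torsor is a fiber of $U\to B$. Lemma \ref{Lspecial} now shows that $s(S)$
does not vanish for the generic fiber.
\end{proof}

\subsubsection*{Imposing the Law Preserves the Remaining Invariant}

We start with the generic linear family over $F_0=k(B)$. By Proposition
\ref{Ppfister}, each $n(\ell_j)$ is represented by a $3$-fold Pfister form $\pi_j$.
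We construct fields $F_0\subset F_1\subset\cdots\subset F_6$ such that, over $F_j$:
\begin{itemize}
\item[(1)] the forms $\pi_1,\ldots,\pi_j$ are hyperbolic;
\item[(2)] the classes $s(\ell_0),s(\ell_{j+1}),\ldots,s(\ell_6)$ are linearly
independent.
\end{itemize}
For $j=0$ this is Lemma \ref{Lindependent}. Assume that $F_{j-1}$ has been
constructed. Over this field $e_3(\pi_j)=s(\ell_j)$ is not zero. So the Pfister
form $\pi_j$ is not hyperbolic, and therefore it is anisotropic. We put
$F_j=F_{j-1}(\pi_j)$. By (F3), $\pi_j$ is hyperbolic over $F_j$, and the kernel of
$$H^3(F_{j-1})\to H^3(F_j)$$
is $\{0,s(\ell_j)\}$. By the induction hypothesis, this kernel has zero
intersection with the span of $s(\ell_0),s(\ell_{j+1}),\ldots,s(\ell_6)$. Thus (1)
and (2) hold over $F_j$.

Over $F=F_6$ the family satisfies \eqref{law} by (1), and $s(\ell_0)\neq0$ by (2).
Theorem \ref{Tglobal} is proved.


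\section{Non-Rationality and Hodge Classes}

The generic fiber of $G\to M$ is an $H$-torsor over $k(M)$. We denote by
$$\alpha=s(\ell_0)\in H^3(k(M))$$
the joint invariant of its associated family.

\begin{theorem}\label{Tmain}
Over any algebraically closed field $k$ of characteristic different from $2$, we
have $H^3_{\rm nr}(k(M)/k,\mathbb Z/2)\neq0$. The homogeneous space $M$ is not
retract rational. In particular it is neither rational nor stably rational.
\end{theorem}

\begin{proof}
By Proposition \ref{Plaw}, the family over $k(M)$ satisfies the superposition
law. It still does so over the completion of $k(M)$ at any discrete valuation
which is trivial on $k$. By Theorem \ref{Tlocal}, all residues of $\alpha$ vanish.
So $\alpha$ is unramified.

Now take the field $F$ and the family given by Theorem \ref{Tglobal}. By
Propositions \ref{Plinear} and \ref{Plaw}, this family is associated to the fiber
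of $G\to M$ over a point of $M(F)$. Its invariant $s(\ell_0)$ is not zero, so
$\alpha\neq0$ by Lemma \ref{Lspecial}. The remaining assertions follow from (F5).
\end{proof}

For a smooth complex projective variety $X$, let $Z^4(X)$ be the group of
integral Hodge classes of degree four modulo the classes of algebraic cycles. We
use the following theorem of Colliot-Th\'el\`ene and Voisin
\cite[Th\'eor\`eme 1.1]{CTV}. If the Chow group of zero-cycles of $X$ is supported
on a surface, then $Z^4(X)$ is isomorphic to
$H^3_{\rm nr}(\mathbb C(X)/\mathbb C,\mathbb Q/\mathbb Z(2))$.

\begin{theorem}\label{THodge}
Let $k=\mathbb C$, and let $X$ be a smooth projective variety birational to $M$.
There is an integral Hodge class of degree four on $X$ which is not algebraic,
although twice this class is algebraic.
\end{theorem}

\begin{proof}
The variety $X$ is unirational, so its Chow group of zero-cycles is supported on
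a point. By the Merkurjev-Suslin theorem \cite{MS}, the map
$$H^3(\mathbb C(X),\mathbb Z/2)\to H^3(\mathbb C(X),\mathbb Q/\mathbb Z(2))$$
is injective. It commutes with residues. So the image of $\alpha$ is an unramified
class of order two, and it gives an element of order two in $Z^4(X)$.
\end{proof}

\begin{remark}
The proof depends on the existence of non-trivial torsors under $\Spin_9$, which
is what allows $G$ to impose \eqref{law}. It does not decide whether $\GL_N/H$ is
always stably rational for connected $H$, which is Noether's problem for
connected groups. It also leaves open the case of a simple group $G$, the case of
characteristic two, and the least dimension of a counterexample. Over
$\mathbb C$ this dimension lies between $11$ and $219$, by \cite{CZ} and Theorem
\ref{Tmain}.
\end{remark}


\end{document}
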